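\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lo}{\mathcal{L}^{\circ}}
\newcommand{\SL}{SL_2(\mathbb{C})}
\newcommand{\PSL}{PSL_2(\mathbb{C})}

\title{Finite surgeries on hyperbolic knots are integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Doig classified the finite, non-cyclic $p/q$-surgeries on knots in $S^3$ with $p\leq 9$. We classify the finite surgeries with $q\geq 2$, with no bound on $p$. The main step is a proof of the conjecture of Boyer and Zhang that every finite surgery on a hyperbolic knot is integral. It combines a count of $\SL$-characters with restrictions that Heegaard Floer homology places on the Turaev torsion of a toroidal L-space.
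\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1971, Moser \cite{moser} determined all Dehn surgeries on torus knots. Among them are many \emph{finite} surgeries, those for which $S^3_{p/q}(K)$ has finite fundamental group. By geometrization, the result of a finite surgery is either a lens space or a Seifert fibered space over $S^2$ with multiplicities $(2,2,k)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$, said to be of type D, T, O, or I. Boyer and Zhang \cite{bz1} proved that a satellite knot with a non-trivial finite surgery is a cable of a torus knot, and Bleiler and Hodgson \cite{bh} studied these cables. This leaves the hyperbolic knots.

A lens space surgery on a hyperbolic knot is integral \cite{cgls}. Boyer and Zhang \cite{bz1} showed that a finite surgery on such a knot is integral or half-integral, and they conjectured that the second case never occurs; see \cite[Problem~1.77]{kirby} and \cite[Conjecture~1.8(3)]{nz}.

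Doig \cite[Theorems~2 and~4]{doig} used the Heegaard Floer correction terms to list the finite, non-cyclic surgeries with $p\leq 9$ and the type D manifolds which are surgeries with $p\leq 32$. The two cases she left open for $p\leq9$ are settled by the fact that knot Floer homology detects $T_{5,2}$ \cite{frw}. The manifolds which arise from integral finite surgeries are now known, through work of Greene \cite{greenelens}, Gu \cite{gu}, and a series of papers ending with that of Ballinger, Ni, Ochse, and Vafaee \cite{bnov}. Recently Schmalian and Sivek \cite[Theorem~1.6]{ss} proved that the pretzel knot $P(-2,3,7)$ is the only hyperbolic knot of genus $g\leq5$ with a finite surgery of slope greater than $4g-3$; see also Guo \cite{guo}.

The best result on half-integral surgeries is due to Li and Ni, who reduced the problem to ten slopes, and to Ni and Zhang, who removed two of them. Write $[r,\ell;a,b]$ for the $(r,\ell)$-cable of $T_{a,b}$, where $\ell$ is the winding number.\footnote{We replace a knot by its mirror image when necessary, so that surgery slopes are positive. The \emph{distance} between slopes $\alpha$ and $\beta$ is $|\alpha\cdot\beta|$. A \emph{sum of lens spaces} is a connected sum of any number of them, possibly one or none.}

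\begin{thm}[\cite{ln}, {\cite[Theorem~1.3]{nz}}]\label{thm:known}
If a hyperbolic knot has a non-integral finite surgery, then the slope is one of the eight half-integers in Table~\ref{table}, and the knot has the same knot Floer homology as the cable in that row.
\end{thm}

\begin{table}[ht]
\[
\begin{array}{l|c|c|l}
[r,\ell;a,b] & \text{genus} & n=r\ell & \text{non-integral finite slopes}\\ \hline
{[11,2;3,2]} & 7 & 22 & 43/2,\ 45/2,\ 67/3\\
{[13,2;3,2]} & 8 & 26 & 51/2,\ 53/2,\ 77/3\\
{[19,2;5,2]} & 13 & 38 & 77/2\\
{[21,2;5,2]} & 14 & 42 & 83/2\\
{[17,3;3,2]} & 19 & 51 & 103/2\\
{[19,3;3,2]} & 21 & 57 & 113/2
\end{array}
\]
\caption{The six cables. For each slope listed, $p/q$-surgery gives $S^3_{p/(q\ell^2)}(T_{a,b})$.}\label{table}
\end{table}

The correction terms cannot exclude these slopes, because the cables realize them. We exclude all eight.

\begin{thm}\label{thm:main}
Every non-trivial finite surgery on a hyperbolic knot in $S^3$ is integral.
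\end{thm}

For $q\geq2$, this extends Doig's classification from $p\leq 9$ to all $p$, and it determines the knots as well as the manifolds.

\begin{cor}\label{cor:list}
Up to orientation, the finite $p/q$-surgeries with $q\geq2$ on non-trivial knots are exactly Moser's finite surgeries on torus knots with $q\geq 2$ and the ten surgeries in Table~\ref{table}.
\end{cor}

Ni and Zhang \cite[Theorem~1.4]{nz} also proved that two finite slopes on a hyperbolic knot have distance at most two, and they listed seventeen pairs which might attain this bound. We eliminate fourteen.

\begin{thm}\label{thm:pairs}
If a hyperbolic knot $K$ has two finite slopes at distance two, then either $K=P(-2,3,7)$ and the slopes are $\{17,19\}$, or the slopes are $\{91,93\}$ or $\{99,101\}$.
\end{thm}

Each half-integer in Table~\ref{table} is $n\pm\frac12$, and the proofs concern the integral surgery $N=S^3_n(K)$. On the one hand, the neighboring finite surgery leaves room for very few rigid representations of $\pi_1N$. On the other hand, $N$ is an L-space whose torsion vanishes at many characters, and we deduce from this that it has too many rigid representations unless it is a sum of lens spaces. The hard case is that of toroidal $N$. There we repeatedly replace one side of an incompressible torus by a solid torus, using the torsion to choose a side for which rigidity is preserved.

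The first half is a variation on the arguments of \cite{cgls,bz1,bz2}; quotients of trace functions were used in a related way by Dunfield \cite{dunfield}. The second half rests on the work of Rasmussen and Rasmussen \cite{rr} and of Hanselman, Rasmussen, and Watson \cite{hrw}, and on the standard pinching construction for degree one maps (see \cite{rong}).

Section~\ref{sec:char} contains the count of characters and Section~\ref{sec:tau} the facts about torsion. The results above are proved in Section~\ref{sec:results}, and Section~\ref{sec:conj} records what remains open.

\section{Characters of finite surgeries}\label{sec:char}

Let $M$ be the exterior of a hyperbolic knot in $S^3$, with meridian $\mu$, and let $\mathcal X(M)$ be its $\SL$-character variety. For $\gamma\in\pi_1\partial M$, let $f_\gamma$ be the function $(\tr\rho(\gamma))^2-4$ on $\mathcal X(M)$.

\begin{thm}[\cite{cgls,bz2}]\label{thm:cs}
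Let $z$ be a point on the smooth projective model of a one-dimensional component of $\mathcal X(M)$ which contains an irreducible character.
\begin{itemize}
\item[(a)] There is a homomorphism $l_z\colon H_1(\partial M)\to\Z$ such that the order of the pole of $f_\gamma$ at $z$ is $|l_z(\gamma)|$. If $l_z\neq0$, its kernel is spanned by a boundary slope.
\item[(b)] Suppose that $l_z=0$, that $\beta$ is a finite slope and not a boundary slope, and that $\ord_zf_\beta>\ord_zf_\delta$ for some slope $\delta$. Then $z$ lies over the character of a representation $\rho$ with $\rho(\beta)=\pm I$ and with non-cyclic image in $\PSL$.
\end{itemize}
\end{thm}

These are Lemma~1.4.1 and Propositions~1.3.9, 1.5.2, and~1.6.1 of \cite{cgls}. For curves other than the canonical one, see \cite[Sections~4 and~5]{bz2}. The next lemma is also standard (compare \cite{bz1}).

\begin{lem}\label{lem:smooth}
Let $\gamma,\delta$ be a basis of $\pi_1\partial M$. Let $\rho\colon\pi_1M\to\SL$ be irreducible, with no parabolics in its image, with $\rho(\gamma)=\pm I$, and with $H^1(M(\gamma);\Ad\rho)=0$. Then $\mathcal X(M)$ is a smooth curve near the character of $\rho$. At this point $f_\delta\neq0$, and $f_\gamma$ has a zero of order exactly two.
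\end{lem}

\begin{proof}
Since $\mu$ normally generates $\pi_1M$, we have $\rho(\delta)\neq\pm I$, so $f_\delta\neq 0$. Let $u\in Z^1(\pi_1M;\Ad\rho)$. As $\gamma$ and $\delta$ commute, $u(\gamma)$ lies on the line fixed by $\Ad\rho(\delta)$, which consists of semisimple matrices. If $u(\gamma)=0$, then $u$ descends to $\pi_1M(\gamma)$ and is a coboundary. Hence $\dim Z^1\leq4$. By Thurston's bound \cite[Proposition~3.2.1]{cs}, each component of the representation variety through $\rho$ has dimension at least $4$. So $\rho$ and its character are smooth points, and a cocycle $u$ tangent to the curve of characters has $u(\gamma)\neq0$. Along a path $\rho_s$ with derivative $u$, we have $f_\gamma=2s^2\tr(u(\gamma)^2)+O(s^3)$, and $\tr(u(\gamma)^2)\neq0$.
\end{proof}

For a finite slope $\beta$, let $c(\beta)$ be the number of characters of irreducible $\rho\colon\pi_1M\to\SL$ with $\rho(\beta)=\pm I$. Up to conjugacy, $\pi_1M(\beta)$ has the following irreducible representations in $\PSL$ (see \cite[Lemma~5.3]{bz1}): one onto $A_4$ in type T; one onto $S_4$ and one onto $S_3$ in type O; two onto $A_5$ in type I; and one onto $S_3$ for multiplicities $(2,2,3)$. Each has two lifts to $\SL$ on $\pi_1M$. The two lifts have the same character exactly when the image in $\PSL$ has an abelian subgroup of index two. This gives
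\begin{equation}\label{eq:count}
\begin{array}{c|ccccc}
M(\beta)& S^3\text{ or lens space}&(2,2,3)&\text{T}&\text{O}&\text{I}\\ \hline
c(\beta)&0&1&2&3&4
\end{array}
\end{equation}

Let $Z$ be a closed $3$-manifold. Call an irreducible representation $\rho\colon\pi_1Z\to\PSL$ \emph{good} if $H^0(Z;\Ad\rho)=H^1(Z;\Ad\rho)=0$, its image contains no parabolics, and each element of finite order in its image has prime power order. A \emph{good pair} consists of two non-conjugate good representations, at least one of whose images has no abelian subgroup of index two.

\begin{prop}\label{prop:few}
Let $\alpha,\delta$ be a basis of $H_1(\partial M)$ such that $\beta_\pm=\alpha\pm\delta$ are both finite slopes, one of which may be $\mu$. If $c(\beta_+)+c(\beta_-)\leq4$, then $M(\alpha)$ has no good pair.
\end{prop}

\begin{proof}
By \cite[Theorem~2.0.3]{cgls}, if a finite slope is a boundary slope, then every filling at distance greater than one from it contains a closed incompressible surface of positive genus. Since $|\beta_+\cdot\beta_-|=2$, neither $\beta_+$ nor $\beta_-$ is a boundary slope.

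A good pair lifts to at least three points of $\mathcal X(M)$ to which Lemma~\ref{lem:smooth} applies with $\gamma=\alpha$. Let $C$ be the disjoint union of the smooth projective models of the curves through them. The function $\varphi=f_\alpha/f_\delta$ has a double zero at each of these points. So it is non-constant on each component of $C$, and its total degree is at least $6$.

We compute the degree again from the fiber over $1$. Expressing traces in terms of eigenvalues gives
\begin{equation}\label{eq:sine}
(\varphi-1)^2=\frac{f_{\beta_+}}{f_\delta}\cdot\frac{f_{\beta_-}}{f_\delta}.
\end{equation}
Suppose $\varphi(z)=1$. Then $|l_z(\alpha)|=|l_z(\delta)|$, so $l_z$ kills $\beta_+$ or $\beta_-$, and therefore $l_z=0$ by Theorem~\ref{thm:cs}(a). By \eqref{eq:sine}, Theorem~\ref{thm:cs}(b) applies to one of $\beta_\pm$. So $z$ lies over the character of a representation $\rho$ with finite non-cyclic image, which is necessarily irreducible. By Lemma~\ref{lem:smooth}, $z$ is the only point over this character and $f_\delta(z)\neq0$. Moreover, $\ord_zf_{\beta_\pm}$ is $2$ if $\rho(\beta_\pm)$ is central and is $0$ otherwise. Thus $\ord_z(\varphi-1)$ is the number of signs for which $\rho(\beta_\pm)$ is central. Summing over $z$ gives $\deg\varphi\leq c(\beta_+)+c(\beta_-)\leq4$, a contradiction.
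\end{proof}

\section{The invariant $\tau(X)$}\label{sec:tau}

From now on, a \emph{character} of a space $W$ is a homomorphism $\chi\colon H_1(W)\to\C^*$. It is \emph{acyclic} if $H_*(W;\C_\chi)=0$. We write $\tau_\chi(W)$ for the Reidemeister torsion, taken to be $0$ when $\chi$ is not acyclic. For a finite subset $B$ of an abelian group, put $\chi(B)=\sum_{h\in B}\chi(h)$.

\begin{lem}\label{lem:fourier}
Let $B$ be a subset of a finite abelian group $G_1\oplus\dots\oplus G_k$. If $\chi(B)=0$ whenever $\chi$ is non-trivial on at least two summands, then $B$ is invariant under all the summands but at most one.
\end{lem}

\begin{proof}
By Fourier inversion, the indicator function of $B$ has the form $u_1(h_1)+\dots+u_k(h_k)$ with each $u_i$ real. If two of the $u_i$ were non-constant, it would take at least three values.
\end{proof}

\subsection*{Floer simple manifolds}
We use Floer homology with $\Z_2$ coefficients. For $X$ with torus boundary, let $\Lo(X)$ be the interior of the set of L-space filling slopes.

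\begin{thm}[{\cite[Theorem~13]{hrw}}]\label{thm:glue}
If $X_1$ and $X_2$ have incompressible torus boundary, then $X_1\cup X_2$ is an L-space if and only if every slope lies in $\Lo(X_1)$ or in $\Lo(X_2)$.
\end{thm}

By a \emph{piece} we mean a compact, oriented, irreducible $X$ with incompressible torus boundary, such that $\Lo(X)\neq\emptyset$ and some slope $\lambda$ is zero in $H_1(X)$. Note that $\lambda\notin\Lo(X)$. We have $H_1(X)=\langle g\rangle\oplus T$, where $T$ is finite and $g$ generates the infinite cyclic image of $H_1(\partial X)$. A slope at distance $e$ from $\lambda$ represents $\pm eg$.

The Turaev torsion $\tau(X)$ is a formal sum of elements of $H_1(X)$, defined up to translation. For each $h\in H_1(X)$, the product $(1-[h])\tau(X)$ is a finite sum, and its image under a non-trivial character $\chi$ is $(1-\chi(h))\tau_\chi(X)$; see \cite{turaev}.

\begin{thm}[{\cite[Propositions~1.4 and~2.2, Theorem~1.6, Corollary~2.3]{rr}}]\label{thm:rr}
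Let $X$ be a piece.
\begin{itemize}
\item[(a)] $\tau(X)=\sum_{s\in S}[s]$ for a set $S\subset H_1(X)$. For each $c\in T$, the set $S_c=\{k: kg+c\in S\}$ is bounded below and contains all large integers.
\item[(b)] If $v\in\Lo(X)$ and $e=|v\cdot\lambda|$, then $S+eg\subset S$.
\item[(c)] The Laurent polynomial $\Delta_X(t)=(1-t)\sum_{c\in T}\sum_{k\in S_c}t^k$ has breadth one more than the Thurston norm of $X$. In particular it has at least two terms.
\end{itemize}
\end{thm}

By duality, $\Delta_X$ is palindromic. We call $X$ \emph{cyclotomic} if all roots of $\Delta_X$ are roots of unity, and \emph{plain} if $S+T=S$. For any set $S$ as in (a), let $\nu_c$ be the value at $t=1$ of the Laurent polynomial $\sum_{k\in S_c}t^k-(1-t)^{-1}$. We call $S$ \emph{centered} if $\nu_c$ does not depend on $c$.

\begin{lem}\label{lem:center}
The set $S$ of a piece is centered, and $S+g\not\subset S$. Hence no slope at distance one from $\lambda$ lies in $\Lo(X)$.
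\end{lem}

\begin{proof}
Let $\chi\neq1$ satisfy $\chi(g)=1$. It is not acyclic on $\partial X$, so by duality it is not acyclic on $X$. Thus $\sum_c\chi(c)\nu_c=\tau_\chi(X)=0$ for all such $\chi$, and $S$ is centered. If $S+g\subset S$, then the $S_c$ are rays, and they coincide because $S$ is centered. This contradicts Theorem~\ref{thm:rr}(c).
\end{proof}

\begin{lem}\label{lem:four}
If $X$ is a plain piece and some $v\in\Lo(X)$ has $|v\cdot\lambda|\leq4$, then $X$ is cyclotomic.
\end{lem}

\begin{proof}
Let $e=|v\cdot\lambda|\in\{2,3,4\}$. Then $|T|^{-1}(1+t+\dots+t^{e-1})\Delta_X(t)=(1-t^e)\sum_{k\in S_0}t^k$ is a palindromic sum of $e$ distinct monomials. Up to a power of $t$, it is $1+t^a$, $1+t^a+t^{2a}$, or $(1+t^a)(1+t^b)$.
\end{proof}

\subsection*{Calculating $\tau(X)$ from a filling}
For the rest of this section, $X$ is a piece and $\sigma\neq\lambda$ is a slope such that
\begin{equation}\label{eq:hyp}
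H_1(X(\sigma))\text{ is cyclic, and every slope at distance one from $\sigma$ lies in }\Lo(X).
\end{equation}
Put $m=|\sigma\cdot\lambda|$, which is at least $2$. Then $H=H_1(X(\sigma))=A\oplus T$, where $A\cong\Z_m$ is generated by $g$ and $|T|$ is prime to $m$. The slopes at distance one from $\sigma$ represent the classes $\pm(q+km)g$ with $k\in\Z$, for some $0<q<m$ prime to $m$. We are free to exchange $q$ with $m-q$. By Theorem~\ref{thm:rr}(b) and Lemma~\ref{lem:center},
\begin{equation}\label{eq:closed}
S+qg\subset S,\qquad S+(m-q)g\subset S,\qquad 2\leq q\leq m-2.
\end{equation}
Let $J\subset H$ be the image of $S\setminus(S+qg)$.

\begin{lem}\label{lem:J}
\leavevmode
\begin{itemize}
\item[(a)] $J$ meets each coset of $A$ in $q$ points, and $\chi(J)=(1-\chi(qg))\tau_\chi(X)$ for each non-trivial character $\chi$ of $H$.
\item[(b)] Exchanging $q$ with $m-q$ replaces $J$ by a translate of its complement.
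\item[(c)] Any centered set which satisfies the inclusions in \eqref{eq:closed} and gives the same $J$ is a translate of $S$ by a multiple of $mg$. In particular, an element of $T$ which preserves $J$ also preserves $S$.
\end{itemize}
\end{lem}

\begin{proof}
For $h\in H$, let $F(h)$ be the least coefficient of $g$ among the elements of $S$ above $h$. Since $S+mg\subset S$, the function $F$ determines $S$. By \eqref{eq:closed}, $F(h)-F(h-qg)$ is $q$ or $q-m$. In the first case no element of $S\setminus(S+qg)$ lies above $h$, and in the second exactly one does. As $|S_c\setminus(S_c+q)|=q$, this proves (a). An element of $S\setminus(S+(m-q)g)$ lies above $h-qg$ exactly in the first case, which proves (b). Finally, $J$ determines $F$ on each coset $A+c$ up to adding a constant $km$, and adding this constant changes $\nu_c$ by $-km$. This proves (c).
\end{proof}

\begin{lem}\label{lem:lens}
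If $X(\sigma)$ is a sum of lens spaces, then $X$ is cyclotomic. If $X$ is also plain, then $q\equiv\pm ab\pmod m$ for coprime integers $a,b\geq2$ with $ab+a+b\leq m$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to one summand.} The core of the filling represents $\pm\kappa$, where $\kappa=qg$. By Lemma~\ref{lem:J}(a) and multiplicativity of torsion,
\[
\chi(J)\doteq(1-\chi(\kappa))^2\,\tau_\chi(X(\sigma))\qquad(\chi\neq1),
\]
where $\doteq$ allows a factor $\pm\chi(h)$ with the sign and $h$ independent of $\chi$. A character which is non-trivial on two summands of a connected sum is not acyclic. By Lemma~\ref{lem:fourier}, $J$ is therefore invariant under the first homology $P$ of all the summands but one. The order of $P\cap A$ divides both $q$ and $m$, so $P\subset T$. By Lemma~\ref{lem:J}(c), $S$ is $P$-invariant.

Denote quotients by $P$ with a prime, and put $d=|T'|$. For non-trivial characters $\chi$ of $H'$, we have $\tau_\chi(X(\sigma))\doteq|P|(1-\chi(x))^{-1}(1-\chi(y))^{-1}$, where $x$ and $y$ each generate $H'$. Hence
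\begin{equation}\label{eq:lens}
\chi(J')\doteq\frac{(1-\chi(\kappa))^2}{(1-\chi(x))(1-\chi(y))}.
\end{equation}
After changing the signs of $x$ and $y$ if necessary, write $\kappa=k_1x=k_2y$ with $1\leq k_i\leq|H'|/2$. Set
\[
R=\sum_{0\leq i<k_1}\ \sum_{0\leq j<k_2}[ix+jy],
\]
and regard $R$ as a function on $H'$. The right side of \eqref{eq:lens} is $\chi(R)$. So, up to sign and an additive constant, $R$ is the indicator function of a translate of $J'$. In particular, $R$ takes exactly two values, and they differ by one.

\emph{Step 2: the terms of $R$ are distinct.} We have
\[
(1-[x])R=\sum_{0\leq j<k_2}[jy]-\sum_{0\leq j<k_2}[\kappa+jy],
\]
with no cancellation because $2k_2\leq|H'|$. There is a similar formula for $(1-[y])R$. So for $0\leq i<k_1$ and $0\leq j<k_2$,
\[
R(jy)-R(jy-x)=R(ix)-R(ix-y)=R(\kappa+ix-y)-R(\kappa+ix)=1.
\]
If two terms of $R$ coincide, then $ux=\pm wy$ for some $0<u<k_1$ and $0<w<k_2$. If $ux=wy$, take $h=wy$. Then $h-x=(u-1)x$, and
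\[
R(h)=R(h-x)+1=R(h-x-y)+2.
\]
If $ux=-wy$, take $h=(k_2-1-w)y$. Then $h-x+y=\kappa+(u-1)x$, and
\[
R(h)=R(h-x)+1=R(h-x+y)+2.
\]
Both contradict Step~1. Hence $R$ is the indicator function of a translate of $J'$ or of its complement. Translating $S$, and using Lemma~\ref{lem:J}(b) if necessary (which negates $\kappa$, $x$, and $y$), we may assume that it is the indicator function of $J'$. Thus $k_1k_2=qd$.

\emph{Step 3: $S'$ is a semigroup.} Since $\kappa$ has order $m$ in a cyclic group of order $md$, we have $k_1=da$ and $k_2=db$, both prime to $m$, and $q=dab$. The equations $k_1x=k_2y=qg$ show that the components of $x$ and $y$ in $A$ are $bg$ and $ag$. Lift $x$ and $y$ to $\tilde x\in bg+T'$ and $\tilde y\in ag+T'$ in $G=\langle g\rangle\oplus T'$. Then $k_1\tilde x=k_2\tilde y=qg$. Let
\[
B=\{i\tilde x+j\tilde y: 0\leq i<k_1,\ 0\leq j<k_2\},
\]
which has $qd$ elements and injects into $H'$ by Step~2.

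Suppose $u\tilde x+w\tilde y=k\,qg$ with $|u|<k_1$, $|w|<k_2$, and $(u,w)\neq(0,0)$. Then $k=u/k_1+w/k_2$, so up to sign $k$ is $0$ or $1$. The first case contradicts Step~2. So does the second, since then $u,w>0$ and $(u-k_1)\tilde x+w\tilde y=0$. As $\langle qg\rangle$ has index $qd$ in $G$, the set $B$ is a complete set of coset representatives for it.

The semigroup $S^*$ generated by $0$, $\tilde x$, and $\tilde y$ is therefore the disjoint union of the sets $B+k\,qg$ with $k\geq0$, and
\[
\sum_{s\in S^*}[s]=\frac{1-[qg]}{(1-[\tilde x])(1-[\tilde y])}.
\]
The right side vanishes at each character $\chi\neq1$ of $G$ with $\chi(g)=1$, so $S^*$ is centered. Write $mg=h+k\,qg$ with $h\in B$. The coefficient of $g$ in $h$ is less than $2q$, and $m>q$, so $k\geq0$. Also $k\neq0$, because $B$ injects into $H'$. Hence $(m-q)g\in S^*$. By Lemma~\ref{lem:J}(c), applied to the preimage of $S^*$ in $H_1(X)$, the set $S'$ is a translate of $S^*$. So, up to a power of $t$,
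\[
\Delta_X(t)=|P|\,\frac{(1-t)(1-t^q)}{(1-t^a)(1-t^b)},
\]
and $X$ is cyclotomic.

If $X$ is plain, then $J'$ is $T'$-invariant. Since \eqref{eq:lens} is non-zero for faithful $\chi$, this forces $d=1$ and $q=ab$. The semigroup generated by $a$ and $b$ then contains all large integers but not $1$, so $a,b\geq2$ are coprime. It also contains $m-ab$, which is prime to $ab$ and hence at least $a+b$.
\end{proof}

\section{$\tau(X)$ as an obstruction to half-integral surgery}\label{sec:results}

Fix a row of Table~\ref{table}. Let $K$ be a knot which has a positive L-space surgery and the Alexander polynomial of the cable in that row, and put $N=S^3_n(K)$. The genus of $K$ is the one in the table, so $n>2g(K)-1$ and $N$ is an L-space \cite{os}.

\begin{prop}\label{prop:many}
Either $N$ is a sum of lens spaces, or $N$ has a good pair.
\end{prop}

Note that $n=r\ell$ is squarefree. Call a character of order dividing $n$ \emph{mixed} if its order divides neither $r$ nor $\ell$. We have
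\[
\Delta_K(t)=\frac{(t^n-1)(t-1)}{(t^r-1)(t^\ell-1)}\,\Delta_{T_{a,b}}(t^\ell),
\]
and the roots of the last factor have order $12$, $18$, or $20$, none of which divides $n$. A character $\chi\neq1$ of $N$ is acyclic exactly when $\Delta_K(\chi(\mu))\neq0$, that is, exactly when it is not mixed.

Call an L-space $Z$ \emph{admissible} if
\begin{itemize}
\item[(i)] there is a degree one map $N\to Z$;
\item[(ii)] no mixed character of $Z$ is acyclic;
\item[(iii)] $|H_1(Z)|\notin\{3,6\}$ in the case $n=42$.
\end{itemize}
Thus $N$ is admissible. A degree one map is surjective on $\pi_1$ and on homology with local coefficients. So if $Z$ is admissible, then $H_1(Z)$ is cyclic of order dividing $n$, and each non-trivial character of $Z$ which is not mixed is acyclic. Also, the linking form of $Z$ is an orthogonal summand of that of $N$, which takes the value $\pm1/n$ on $\mu$.

\subsection*{The atoroidal case}

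\begin{lem}\label{lem:atoroidal}
Let $Z$ be admissible and irreducible, with no incompressible torus. If $Z$ is neither $S^3$ nor a lens space, then it has a good pair.
\end{lem}

\begin{proof}
If $Z$ is hyperbolic, its holonomy representation and the complex conjugate of it form a good pair, by Weil rigidity. Otherwise, by geometrization, $Z$ is Seifert fibered over $S^2$ with three multiplicities $a_i\geq2$. They have no common factor because $H_1(Z)$ is cyclic, and at most one of them equals $2$ because $4\nmid|H_1(Z)|$.

They are not $(2,3,3)$. If they were, $|H_1(Z)|$ would be an odd multiple of $3$, so $\ell=3$ or $n=42$. For $\ell=3$, the knot group would map onto $A_4$, so the first homology of the three-fold cyclic branched cover of $K$ would have even order. But this order is $|\Delta_K(e^{2\pi i/3})|^2=r^2$. For $n=42$, we would have $|H_1(Z)|=21$ by (iii). A manifold of type T is determined up to orientation by this order \cite[Theorem~6]{doig}, so $Z=\pm S^3_{21/4}(T_{3,2})$. Its linking form is $\pm4/21$, while the summand of order $21$ in $H_1(N)$ has form $\pm2/21$. These are not isomorphic, since the squares of units modulo $21$ are $1$, $4$, and $16$.

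Suppose $b_i>1$ is a prime power dividing $a_i$, for $i=1,2,3$. The $b_i$ have no common factor, so the $(b_1,b_2,b_3)$ triangle group is spherical or hyperbolic. We obtain a representation $\rho$ of $\pi_1Z$ onto a finite or cocompact Fuchsian subgroup of $\PSL$, and we claim that it is good. The conditions on the image and on $H^0$ are clear. A cocycle vanishes on the central fiber class because $H^0=0$. Its values on the three elliptic generators each lie in a plane, and the product relation imposes three independent conditions on them. So $\dim Z^1=3$ and $H^1=0$.

Now take $b_i$ to be a prime factor of $a_i$ which is at least $5$, if there is one, and otherwise the largest of $4,3,2$ dividing $a_i$. At most one $b_i$ equals $2$, so the image of $\rho$ has no abelian subgroup of index two. It remains to find a second good representation. If some $b_i\geq5$, apply to $\rho$ an automorphism of $\C$ which moves $\cos(2\pi/b_i)$. If some $b_i=4$, replace it by $2$. In the remaining case the $b_i$ are $2,3,3$, so some $a_i=6$, and we replace the corresponding $b_i$ by $2$.
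\end{proof}

\subsection*{The toroidal case}
Suppose that $Z$ is admissible and irreducible, and that an incompressible torus splits it as $X_1\cup X_2$. Let $T_i$ be the torsion subgroup of $H_1(X_i)$. Let $\lambda_i$ be the slope whose class lies in $T_i$, let $o_i$ be the order of that class, and put $m=|\lambda_1\cdot\lambda_2|$. The Mayer--Vietoris sequence gives $|H_1(Z)|=m\,o_1o_2|T_1||T_2|$. This number is squarefree, so $o_1=o_2=1$.

By Theorem~\ref{thm:glue}, $\lambda_1\in\Lo(X_2)$ and $\lambda_2\in\Lo(X_1)$, so both sides are pieces. By Lemma~\ref{lem:center} and Theorem~\ref{thm:glue}, each $X_i$ satisfies \eqref{eq:hyp} with $\sigma=\lambda_{3-i}$. We write $g_i,q_i,J_i$ for the resulting data. Then
\[
H_1(Z)=A\oplus T_1\oplus T_2,\qquad J_i\subset A\oplus T_i,\qquad q_1q_2\equiv\pm1\pmod m,
\]
where $A\cong\Z_m$ is the image of the homology of the torus. A character which is non-trivial on $A$ is acyclic on the torus, so Mayer--Vietoris and Lemma~\ref{lem:J}(a) give
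\begin{equation}\label{eq:product}
\chi\text{ is acyclic on }Z\iff\chi(J_1)\chi(J_2)\neq0\qquad(\chi|_A\neq1).
\end{equation}

\begin{lem}\label{lem:m}
The integer $m$ divides $r$, and $m\in\{7,11,13,17,19,21\}$. At least one side is plain, and both are plain if $m\neq7$.
\end{lem}

\begin{proof}
By \eqref{eq:closed}, $m\notin\{1,2,3,6\}$. So for the first claim we must show that $\ell\nmid m$. If $\ell\mid m$, then either $m=\ell p$ for a prime $p\mid r$, or $m=42$.

Suppose $m=\ell p$. Every extension to $H_1(Z)$ of a faithful character of $A$ is mixed, and the extensions over $T_1$ and $T_2$ can be chosen independently. By \eqref{eq:product}, there is an $i$ such that $\chi(J_i)=0$ for all of these extensions. Averaging over them gives $\chi(J_i\cap A)=0$, and by Galois conjugation this holds for every faithful character of $A$. By Lemma~\ref{lem:fourier}, $q_i=|J_i\cap A|$ is divisible by $\ell$ or by $p$, which is impossible.

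Suppose $m=42$, so that $T_1=T_2=0$. The linking form of $Z$ is $\pm q_1/42$, that of the lens space obtained by replacing each $X_i$ by a solid torus with meridian $\lambda_i$. Hence $\pm q_1$ is the square of a unit, so $q_1\equiv\pm1,\pm5,\pm17\pmod{42}$. In view of \eqref{eq:closed}, we may assume $q_1=17$ and $q_2=5$. Since $\Delta_{X_i}$ is palindromic, $J_i$ is invariant under a reflection of $\Z_{42}$. It has odd size, so after translation $0\in J_i=-J_i$.

If $\chi$ has order $14$, then $\chi(J_2)\neq0$, since modulo the prime above $7$ it is a sum of five terms $\pm1$. Suppose that $\chi$ has order $42$ and $\chi(J_2)=0$. Divide $J_2$ into seven parts by the cosets of $\Z_6$; at least one part is empty. The only linear relation over $\mathbb Q(e^{2\pi i/3})$ among the seventh roots of unity is that they sum to zero, so $\chi$ vanishes on each part. Thus no part has size $1$ or $5$. By symmetry the part containing $0$ has odd size, hence size $3$, and the other two points lie in parts of size $1$. This is a contradiction.

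By \eqref{eq:product}, therefore, $\chi(J_1)=0$ for every $\chi$ of order $14$ or $42$. By Fourier inversion in $\Z_3$ and Lemma~\ref{lem:fourier}, each of the three cosets of $\Z_{14}$ meets $J_1$ in a set whose size is even or $7$. By symmetry these sizes are $s,s',s'$, with $s+2s'=17$. Then $s=7$ and $s'=5$, again a contradiction. This proves the first claim.

Suppose now that $T_i\cong\Z_\ell$, say for $i=2$. Let $\chi$ be non-trivial on $T_2$ and trivial on $T_1$. If $\chi|_A=1$, then $\chi(J_2)=0$ by Lemma~\ref{lem:J}(a). Otherwise $\chi$ is mixed, but on $A\oplus T_1$ it agrees with a non-trivial character of order dividing $r$, which is acyclic on $Z$. So $\chi(J_1)\neq0$, and again $\chi(J_2)=0$. Hence $J_2$ is $T_2$-invariant, and $X_2$ is plain by Lemma~\ref{lem:J}(c).

So a side is plain whenever $|T_i|$ divides $\ell$. This can fail only if $n=42$, $m=7$, and $3\mid|T_i|$, and then only for one side.
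\end{proof}

\begin{lem}\label{lem:choice}
The sides can be numbered so that $X_1$ is cyclotomic and $X_2(\lambda_1)$ is not a sum of lens spaces.
\end{lem}

\begin{proof}
We first show that some side is cyclotomic. If $m=7$, then $\min(q_i,m-q_i)\leq3$, so Lemma~\ref{lem:four} applies to a plain side. Otherwise both sides are plain. The map $v\mapsto(v\cdot\lambda_1,v\cdot\lambda_2)$ embeds the homology of the torus in $\Z^2$ with index $m<25$, so two points of $\{0,\dots,4\}^2$ lie in the same coset. Hence some slope $v$ has $|v\cdot\lambda_1|\leq 4$ and $|v\cdot\lambda_2|\leq4$. It lies in $\Lo(X_i)$ for some $i$, and Lemma~\ref{lem:four} applies to that side.

Number the sides so that $X_1$ is cyclotomic. If $X_2(\lambda_1)$ is a sum of lens spaces, then $X_2$ is cyclotomic by Lemma~\ref{lem:lens}. We can then exchange the sides, unless $X_1(\lambda_2)$ is also a sum of lens spaces.

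In that case Lemma~\ref{lem:lens}, applied to a plain side, gives $m\geq11$, so both sides are plain. As $m\leq21$, the same lemma gives $q_i\equiv\pm Q_i\pmod m$, where $Q_i=6$, or $Q_i=10$ and $m\geq17$, or $Q_i=12$ and $m\geq19$. We need $m$ to divide $Q_1Q_2\pm1$. But neither $35$ nor $37$ has a divisor between $11$ and $21$. None of $59,61,99,101$ has a divisor between $17$ and $21$. None of $71,73,119,121,143,145$ has a divisor between $19$ and $21$. So this case does not occur.
\end{proof}

\begin{lem}\label{lem:pinch}
Suppose that $X_1$ is cyclotomic, and put $Z'=X_2(\lambda_1)$. Then $Z'$ is admissible, and there is a degree one map $Z\to Z'$ which is not injective on $\pi_1$. If $Z'$ has a good pair, then so does $Z$.
\end{lem}

\begin{proof}
Write $Z'=V\cup X_2$, where $V$ is a solid torus. Since $\lambda_1$ bounds a surface in $X_1$, the identity map of the torus extends to a map $X_1\to V$. This gives a degree one map $Z\to Z'$ which kills the non-trivial element $\lambda_1\in\pi_1Z$.

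Let $\chi$ be a character of $X_1$ which is either trivial or acyclic, and let $\chi$ also denote the character of $V$ with the same restriction to the torus. Then $H^*(X_1;\C_\chi)$ and $H^*(V;\C_\chi)$ both inject into the cohomology of the torus, with the same image. So Mayer--Vietoris gives:
\begin{itemize}
\item[($*$)] If a local system on $Z$ restricts on $X_1$ to a sum of trivial and acyclic characters, then it has the same Betti numbers as the local system on $Z'$ which agrees with it on $X_2$.
\end{itemize}

The manifold $Z'$ is an L-space because $\lambda_1\in\Lo(X_2)$. Condition (i) is clear, and (iii) holds because $m$ divides $|H_1(Z')|$. Let $\chi$ be a mixed character of $H_1(Z')=A\oplus T_2$, and extend it trivially over $T_1$. As $m\mid r$, it agrees on $X_1$ with a character of $Z$ of order dividing $r$, so it is trivial or acyclic there. Now ($*$) gives (ii).

Let $\rho'$ be a good representation of $\pi_1Z'$, and let $\gamma$ be the image of the core $g_1$ of $V$. It is diagonalizable, and $\Ad\gamma$ has eigenvalues $1,\zeta,\zeta^{-1}$, where $\zeta$ has the same order as $\gamma$. We claim that there is a trivial or acyclic character $\chi\colon H_1(X_1)\to\langle\zeta\rangle$ with $\chi(g_1)=\zeta$.

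If $\zeta$ is $1$ or has infinite order, take $\chi$ trivial on $T_1$. In the latter case $\chi$ is acyclic because $X_1$ is cyclotomic. Otherwise the order of $\zeta$ is a positive power of a prime $p$. Let $U\subset T_1$ be the largest subgroup of order prime to $p$; it has index $1$ or $p$. Consider the characters with $\chi(g_1)=\zeta$ and $\chi|_U=1$, all of which take values in $\langle\zeta\rangle$. The average of $(1-\zeta)\tau_\chi(X_1)$ over them is $D(\zeta)$, where
\[
D(t)=(1-t)\sum_{c\in U}\sum_{k\in S_c}t^k\in\Z[t^{\pm1}]
\]
and $S$ is the set associated to $X_1$. Since $D(1)=|U|$ is prime to $p$, we have $D(\zeta)\neq0$. So one of these characters is acyclic, and the claim follows. In each case $\chi^{-1}$ is also trivial or acyclic, by duality.

Identify $\langle\zeta\rangle$ with $\langle\gamma\rangle$. Define $\rho$ on $\pi_1Z$ to be $\chi$ on $\pi_1X_1$ and $\rho'$ on $\pi_1X_2$. Then $\rho$ has the same image as $\rho'$, and it is good by ($*$). Since $\pi_1X_2$ maps onto $\pi_1Z'$, non-conjugate representations $\rho'$ give non-conjugate representations $\rho$.
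\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
Call an admissible manifold \emph{bad} if it is not a sum of lens spaces and has no good pair. We show that each bad $Z$ has a degree one map to a bad $Z'$ which is not injective on $\pi_1$.

If $Z$ is irreducible, this follows from Lemmas~\ref{lem:atoroidal}, \ref{lem:choice}, and~\ref{lem:pinch}. If $Z$ is reducible, collapse it onto a prime summand $Z'$ which is not a lens space. This summand is an L-space. The other summands are rational homology spheres, so pulling a local system back from $Z'$ to $Z$ preserves its cohomology. Hence $Z'$ satisfies (ii) and has no good pair. If (iii) failed for $Z'$, then $|H_1(Z)|$ would be $21$ or $42$, and a character of order $21$ would be non-trivial on two summands of $Z$. It would be neither mixed nor acyclic, which is impossible. So $Z'$ is bad.

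If $N$ were bad, we would obtain an infinite sequence $N\to Z_1\to Z_2\to\cdots$ of such maps. A closed orientable $3$-manifold has degree one maps onto only finitely many closed orientable $3$-manifolds \cite{liu}, so two of the $Z_i$ would be homeomorphic. This gives a surjective, non-injective endomorphism of a $3$-manifold group, which contradicts residual finiteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a hyperbolic knot $K$ has a non-integral finite slope $\beta$. By Theorem~\ref{thm:known}, $K$ has the Alexander polynomial of a cable in Table~\ref{table}, and $\beta=n\pm\frac12$. Take $\alpha$ to be the slope $n$ and $\delta$ the slope $n\pm1$, so that $\alpha+\delta=\beta$ and $\alpha-\delta=\mp\mu$. The numerator of $\beta$ is odd, so the surgery is cyclic or of type T or I. By \eqref{eq:count}, $c(\beta)+c(\mu)\leq4$, and by Proposition~\ref{prop:few}, $S^3_n(K)$ has no good pair. By Proposition~\ref{prop:many}, it is a sum of lens spaces.

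It is not a single lens space, since its mixed characters are not acyclic. But Greene \cite{greenecable} proved that only torus knots and their cables have surgeries which are connected sums of two or more lens spaces. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
By Theorem~\ref{thm:main} and \cite[Corollary~1.4]{bz1}, a knot with such a surgery is a torus knot or, up to mirror image, a cable $[r,\ell;a,b]$ with $\ell\geq2$ and $a>b\geq2$. The rest is the calculation of \cite{bh}. For $q\geq 2$, the $p/q$-surgery on this cable is toroidal unless $p=qr\ell\pm1$, in which case it is $S^3_{p/(q\ell^2)}(T_{a,b})$ \cite{gordon}. This manifold has multiplicities $a$, $b$, and $|q\ell(r-ab\ell)\pm1|$, and the last is at least $q\ell-1\geq3$. So it has finite fundamental group exactly when the multiplicities are $(3,2,3)$, $(3,2,5)$, or $(5,2,3)$. This forces $|r-ab\ell|=1$ and $(q,\ell)\in\{(2,2),(2,3),(3,2)\}$, and the solutions are the ten in Table~\ref{table}.
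\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Eight of the seventeen pairs in \cite[Theorem~1.4(4)]{nz} contain a half-integer, and Theorem~\ref{thm:main} excludes them. Six others are the pairs $\{n-1,n+1\}$ for the rows of Table~\ref{table}. For these, the same theorem of \cite{nz} says that $K$ has the knot Floer homology of the cable and that the two surgeries agree with those on the cable. They consist of a lens space and a manifold of type T for $n=22,26$; a lens space and a manifold of type I for $n=38,42$; and manifolds of type O and $(2,2,3)$ for $n=51,57$. In each case $c(n-1)+c(n+1)\leq4$ by \eqref{eq:count}. So the proof of Theorem~\ref{thm:main} applies with $\alpha=n$ and $\delta=\mu$.

The other three pairs are those in the statement. For $\{17,19\}$ the knot has genus $5$, so it is $P(-2,3,7)$ by \cite[Theorem~1.6]{ss}.
\end{proof}

\section{Conjectures}\label{sec:conj}

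We have not excluded the last two pairs in Theorem~\ref{thm:pairs}. Their middle slopes are $92$ and $100$, and Section~\ref{sec:results} needs $n$ to be squarefree in order to know that both rational longitudes are null-homologous. What is left of \cite[Conjecture~1.8(5)]{nz} is the following statement. It would imply that the non-trivial finite slopes of any hyperbolic knot are consecutive integers.

\begin{conj}[Ni--Zhang]
No hyperbolic knot has both $91$ and $93$, or both $99$ and $101$, as finite slopes.
\end{conj}

Our method also gives no information about a single integral finite slope, because Proposition~\ref{prop:few} requires two finite slopes at distance two. Comparing the tables in \cite{nz} with \cite[Theorem~1.6]{ss} and \cite[Theorem~2]{doig} leaves one possible finite, non-cyclic slope below $17$ on a hyperbolic knot, namely $13$ on a knot with the knot Floer homology of $T_{5,3}$. The following special case of Gu's conjecture \cite{gu} would therefore raise the bound in \cite[Corollary~3]{doig} to the value $17$ attained by $P(-2,3,7)$.

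\begin{conj}[Gu]
No hyperbolic knot has $13$ as a finite slope.
\end{conj}

\end{document}
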